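\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[matrix,arrow]{xy}

\title[Topological invariance of spaces of knots and links]{On the topological invariance of spaces of smooth knots and links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Ebar}{\overline{\mathrm{Emb}}}
\newcommand{\tEbar}{\mathrm t\overline{\mathrm{Emb}}}
\newcommand{\tEmb}{\mathrm{tEmb}}
\newcommand{\Imm}{\mathrm{Imm}}
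\newcommand{\tImm}{\mathrm{tImm}}
\newcommand{\Inj}{\mathrm{Inj}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\OO}{\mathrm O}
\newcommand{\VV}{\mathrm V}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\tA}{\widetilde A}
\newcommand{\hq}{/\!\!/}

\begin{document}
\sloppy

\begin{abstract}
Viro asked whether the homotopy type of the space of smooth knots in a 4-manifold can depend on the smooth structure. The question makes sense in every dimension. We show that $\Emb(L,N)\simeq\Emb(L,N')$ for every closed 1-manifold $L$ and all homeomorphic smooth manifolds $N$, $N'$ of dimension $n\neq 4$. For $n=4$ we prove the same for all orientable manifolds and all open manifolds, with no condition on the fundamental group. The equivalence respects the action of $\Diff(L)$. The only case left open is that of closed non-orientable 4-manifolds for which a certain mod~2 number is non-zero. The proof describes smooth links as framed topological ones, following Salvatore and Turchin, and shows that the notion of framing does not depend on the smooth structure.
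\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The space $\Emb(S^1,N)$ of smooth knots in a manifold $N$, and more generally the space $\Emb(L,N)$ of links parametrized by a closed 1-manifold $L$, is a basic example for embedding calculus and a useful tool in the study of diffeomorphisms \cite{AS,Budney,BG,GW,KK,Sinha}. Its definition uses the smooth structure of $N$, and one would like to know how much of that structure it remembers.

For immersions the answer is classical. Thom and Nash \cite{Thom,Nash} showed that the fiber homotopy type of the unit tangent bundle is a topological invariant. Hence so is the homotopy type of $\Imm(S^1,N)$. Viro \cite{Viro} asked whether the space of knots in a 4-manifold is sensitive to the smooth structure. There are two partial answers. Arone and Szymik \cite{AS} considered the question in all dimensions and proved that homeomorphic closed $n$-manifolds have knot spaces of the same $(2n-7)$-type. Knudsen and Kupers \cite{KK} obtained the whole homotopy type for simply connected compact 4-manifolds. Our first result removes the range from the theorem of Arone and Szymik.

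\begin{mainthm}\label{th:a}
Let $N$ and $N'$ be homeomorphic smooth manifolds of dimension $n\neq 4$. For every closed 1-manifold $L$,
\begin{equation}\label{eq:main}
\Emb(L,N)\simeq_{\Diff(L)}\Emb(L,N').
\end{equation}
\end{mainthm}

Here $\simeq_{\Diff(L)}$ means that the two spaces are joined by a zigzag of $\Diff(L)$-equivariant maps which are weak equivalences. In particular, the spaces of unparametrized links are equivalent as well. Nothing is assumed about the tangent bundles or the PL structures of $N$ and $N'$.

A homeomorphism $h\colon N\to N'$ of smooth 4-manifolds has a Casson--Sullivan invariant $\cs(h)\in H^3(N;\Z/2)$, recalled in Subsection~\ref{ss:smoothing}. The method of \cite{KK} requires the two manifolds to have the same formal smooth structure, which in dimension four is the condition $\cs(h)=0$. We replace it by a much weaker one.

\begin{mainthm}\label{th:b}
Let $h\colon N\to N'$ be a homeomorphism of smooth 4-manifolds such that $w_1(N)\smile\cs(h)=0$ in $H^4(N;\Z/2)$. Then \eqref{eq:main} holds for every closed 1-manifold $L$. In particular, it holds whenever $N$ is orientable or has no compact component.
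\end{mainthm}

Thus Viro's question has a negative answer for all orientable 4-manifolds. We do not settle the case $w_1(N)\smile\cs(h)\neq0$, see Subsection~\ref{ss:open}. For $n\geq4$ the equivalences in both theorems are compatible with the map $\Map(L,N)\to\Map(L,N')$ induced by the given homeomorphism.

In higher dimensions the same argument shows that spaces of links do not detect exotic diffeomorphisms either.

\begin{mainthm}\label{th:c}
Let $g$ be a diffeomorphism of a smooth manifold $N$ of dimension $n\geq6$. If $g$ is topologically isotopic to the identity, then the induced self-map of $\Emb(L,N)$ is homotopic to the identity for every closed 1-manifold $L$.
\end{mainthm}

Our starting point is the method of Salvatore and Turchin \cite{ST}, which builds on Lashof's work \cite{Lashof}. They replace a smooth embedding by a topological one together with a linear framing of its germs, and then dispose of the topological part by the Alexander trick. For links, the smooth structure of $N$ enters this description only through one map: the map that sends a tangent line to a short straight arc, regarded as a topological arc. We call it the \emph{direction structure} of $N$, and we prove that it is a topological invariant under the hypotheses above.

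There are two new steps. For $n\geq5$, we give a model of the direction structure of $\R^{n-1}\times\R$ that is preserved by all homeomorphisms of $\R^{n-1}$. It consists of the arcs whose height is a concave quadratic function. This suffices because $\TOP_{n-1}/\OO_{n-1}\to\TOP_n/\OO_n$ is $n$-connected. For $n=4$ that connectivity fails, and the Kirby--Siebenmann class has to be treated separately. We do this by letting the chords of a contractible topological 4-manifold play the role of straight lines.

\subsection{Organization of the paper and other results}\label{ss:org}
Section~\ref{s:examples} discusses examples and the remaining case. Section~\ref{s:conv} collects the known results that we use. In Section~\ref{s:framed} we recover the space of links from the direction structure, and in Section~\ref{s:bundles} we classify direction structures on Euclidean bundles. Theorems~\ref{th:a} and~\ref{th:c} are proved in Section~\ref{s:proof_a}. Section~\ref{s:alex} establishes an Alexander trick for arcs in a contractible 4-manifold, at the level of embedding calculus. Section~\ref{s:proof_b} uses it to prove Theorem~\ref{th:b}.

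\section{Examples and applications}\label{s:examples}

\subsection{Ambient dimension $n\geq5$}
Every homotopy sphere $\Sigma$ of dimension $n\geq5$ is homeomorphic to $S^n$, so $\Emb(L,\Sigma)\simeq\Emb(L,S^n)$. This is in contrast with embeddings of manifolds of larger dimension, for which embedding calculus does distinguish some exotic spheres \cite{KK}. Theorem~\ref{th:a} also applies to Milnor's homeomorphic manifolds with non-isomorphic tangent bundles \cite{Milnor}, and to smooth tori that are not PL homeomorphic to the standard one \cite{KS}.

\subsection{Ambient dimension $n=4$}
Freedman's fake $S^3\times\R$ \cite{Freedman1,Freedman2} represents the non-zero element of $H^3(S^3\times\R;\Z/2)$. By Theorem~\ref{th:b}, its spaces of links are nevertheless those of the standard $S^3\times\R$. The theorem also shows that any two homeomorphic connected 4-manifolds have equivalent spaces of links once a point is removed from each.

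\subsection{The remaining case}\label{ss:open}
For connected $N$, the hypothesis of Theorem~\ref{th:b} can fail only if $N$ is closed and non-orientable. We make no claim about the exotic non-orientable manifolds of Cappell--Shaneson \cite{CS} and Kreck \cite{Kreck}. Our proof uses a homology 3-sphere of Rochlin invariant one to modify the structure along curves with trivial normal bundle. To do the same along an orientation-reversing curve, one would want such a homology sphere with an orientation-reversing diffeomorphism. By Casson's theorem there is none \cite{AM}.

\section{Conventions and prerequisites}\label{s:conv}

Spaces are compactly generated, and we pass freely between spaces and simplicial sets. An \emph{equivalence} is a weak homotopy equivalence. Manifolds have no boundary unless one is mentioned. We write $D^1=[-1,1]$, $\Conf_k(X)$ for the ordered configuration space, and $\hq$ for homotopy orbits.

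\subsection{Spaces of arcs}\label{ss:arcs}
Let $\Inj(U,X)$ be the space of all injective continuous maps, with the compact-open topology. No local flatness is required. For a topological manifold $X$ put
\[
\tA(X)=\Inj(D^1,X),\qquad A(X)=\tA(X)/C_2,
\]
where $C_2$ acts freely by the reflection of $D^1$. For a smooth manifold $N$, let $\tA^d(N)$ and $A^d(N)$ be the corresponding spaces of smooth embeddings, with the $C^\infty$ topology. The derivative at $0$ identifies them, up to equivalence, with the unit and projective tangent bundles $S(TN)$ and $\PP(TN)$.

In Sections~\ref{s:alex} and~\ref{s:proof_b} we also use the simplicial sets $\tEmb$ and $\tImm$ of locally flat embeddings and immersions, as defined in \cite[Subsection~3.1]{ST}. A subscript $\partial$ means that the maps are prescribed near the boundary.

\begin{lemma}\label{l:shrink}
\textup{(a)} The midpoint map $\tA(X)\to X$ is a fibration. For an open $W\subset X$, the inclusion of $\tA(W)$ in the preimage of $W$ is an equivalence.

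\textup{(b)} Let $U$ be a disjoint union of $k$ open intervals. Restriction to one smooth arc in each of them is an equivalence
\[
\Inj(U,X)\to\Conf_k(X)\times_{X^k}\tA(X)^k .
\]

The same holds for smooth and for locally flat embeddings. Part \textup{(b)} also holds when $X$ has a boundary and $U$ contains in addition two collars of $\partial D^1$, on which the embeddings are prescribed near $\partial D^1$. On the right-hand side $X$ is then replaced by its interior.
\end{lemma}

\begin{proof}
The midpoint map is locally trivial, because a point can be moved inside a chart by a continuous family of compactly supported homeomorphisms.

For (b), let $Y_r$, $0<r\leq1$, be the space of $k$-tuples of arcs whose restrictions to $[-r,r]$ are disjoint. These open sets exhaust the target. Each inclusion $Y_1\subset Y_r$ has the homotopy inverse $\gamma(t)\mapsto\gamma(rt)$. The restriction $\Inj(U,X)\to Y_1$ is a homotopy equivalence, because the inclusion of a closed interval in an open one is invertible up to isotopy.

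For (a), argue in the same way with the sets of arcs that send $[-r,r]$ into $W$. Rescaling preserves smoothness and local flatness. Finally, collars do not contribute. A compact family of embeddings is standard on a common smaller collar, and a compact family of interior arcs misses a sufficiently short standard collar.
\end{proof}

\subsection{Embedding calculus}\label{ss:calculus}
Let $F$ be a continuous presheaf on the category of smooth 1-manifolds and embeddings. Restrict $F$ and $\Emb(-,L)$ to finite disjoint unions of open intervals, and let $T_\infty F(L)$ be the derived space of natural maps from the second to the first \cite{BW1}. The canonical map $F(L)\to T_\infty F(L)$ is $\Diff(L)$-equivariant. A natural map which is an equivalence on finite unions of intervals induces an equivalence on $T_\infty$.

For $D^1$ relative to its boundary we use Weiss' original definition \cite{Weiss}. Let $\mathcal O$ be the poset of open sets $U\subsetneq D^1$ that contain $\partial D^1$ and have finitely many components. It is cofiltered, hence contractible, and $T_\infty F(D^1)$ is the homotopy limit of $F$ over $\mathcal O$. In both settings we have the following.

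\begin{itemize}
\item[(T1)] $F\to T_\infty F$ is an equivalence for $F=\Map(-,Y)$ and $F=\Map_\partial(-,Y)$, where $Y$ is any space \cite{Weiss}.
\item[(T2)] $F\to T_\infty F$ is an equivalence for $F=\Emb(-,N)$ and $F=\Emb_\partial(-,N)$, where $N$ is smooth of dimension at least $4$ \cite{GW,GK}.
\end{itemize}

\subsection{Smoothing theory}\label{ss:smoothing}
Let $\TOP_n$ be the group of homeomorphisms of $\R^n$ fixing the origin. We use the following facts from \cite[Essay~V, \S5]{KS} and \cite[Theorem~8.7A]{FQ}.

\begin{itemize}
\item[(S1)] The map $\TOP_k/\OO_k\to\TOP/\OO$ is $(k+2)$-connected for $k\geq5$ and $5$-connected for $k=4$.
\item[(S2)] The only non-zero homotopy group of $\TOP/\OO$ in degrees $\leq6$ is $\pi_3=\Z/2$.
\end{itemize}

By Kister's theorem \cite{Kister}, the tangent microbundle of a topological $n$-manifold $X$ contains an $\R^n$-bundle $\tau X$, unique up to isotopy. It comes with a map $\exp\colon\tau X\to X$ which embeds the fiber over $x$ as a neighborhood of $x$. A smooth structure $N$ on $X$ gives a lift $\ell_N\colon X\to B\OO_n$ of the classifying map $X\to B\TOP_n$. Homotopies of lifts are always understood to be over $B\TOP_n$.

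Given a homeomorphism $h\colon N\to N'$, we use it to view $N$ and $N'$ as two smooth structures on the same $X$. For $n=4$, (S1) and (S2) show that lifts are classified up to homotopy by their difference class with $\ell_N$ in $H^3(X;\Z/2)$. The difference class of $\ell_{N'}$ is $\cs(h)$.

\subsection{Long knots in $D^4$}\label{ss:long}
Let $\VV^t_{4,1}$ and $\VV^{pl}_{4,1}$ be the topological and PL Stiefel spaces of germs of locally flat embeddings $\R\to\R^4$. A bar over an embedding space denotes the homotopy fiber of the map to immersions, taken over the standard inclusion. The following facts are needed only for Theorem~\ref{th:b}.

\begin{itemize}
\item[(D1)] $\tEmb_\partial(D^1,D^4)$ and its PL version are contractible \cite[Lemma~3.1, Proposition~3.4]{ST}.
\item[(D2)] $\tImm_\partial(-,D^4)\simeq\Map_\partial(-,\VV^t_{4,1})$, and similarly in the PL and smooth categories \cite[Section~6]{ST}.
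\item[(D3)] The map $\VV^{pl}_{4,1}\to\VV^t_{4,1}$ is an equivalence. This result dates from the 1970s; we use it as stated in \cite[Section~3]{CK}. The source is simply connected \cite[Subsection~2.5]{ST}.
\item[(D4)] For self-embeddings of $D^1\times D^3$ fixed near $\partial D^1\times D^3$, the maps $\Ebar\to\mathrm{pd}\Ebar\leftarrow\mathrm{pl}\Ebar$ between the smooth, piecewise smooth and PL versions are equivalences. Restriction to the core $D^1\times0$ identifies the outer terms with $\Ebar_\partial(D^1,D^4)$ and $\Omega^2\VV^{pl}_{4,1}$ \cite[Theorem~2.3 and Section~12]{ST}.
\end{itemize}

\section{Spaces of $\sigma$-framed topological embeddings}\label{s:framed}

A \emph{direction structure} on a topological manifold $X$ is a map $\sigma\colon S\to A(X)$. Two direction structures are \emph{equivalent} if they are joined by a zigzag of equivalences over $A(X)$. A smooth structure $N$ on $X$ determines the direction structure
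\[
\sigma_N\colon A^d(N)\to A(X).
\]

The next definition is modeled on the framed embeddings of \cite[Section~10]{ST}. For a smooth 1-manifold $U$, let $\Inj^\sigma(U,X)$ be the space of triples $(f,F,H)$, where $f\in\Inj(U,X)$, $F$ is a map $A^d(U)\to S$, and $H$ is a homotopy from $\sigma\circ F$ to the map $f_*\colon A^d(U)\to A(X)$. This is a continuous presheaf in $U$. There is a natural map
\begin{equation}\label{eq:framing}
\Emb(U,N)\to\Inj^{\sigma_N}(U,X),\qquad f\mapsto(f,f_*,\mathrm{const}).
\end{equation}

\begin{theorem}\label{th:framed}
Let $N$ be a smooth structure on a manifold $X$ of dimension $n\geq4$, and let $L$ be a closed 1-manifold. Then $\Emb(L,N)\to T_\infty\Inj^{\sigma_N}(L,X)$ is an equivalence.
\end{theorem}

\begin{proof}
By (T2) it is enough to show that \eqref{eq:framing} is an equivalence when $U$ is a union of $k$ open intervals. In that case $A^d(U)$ consists of $k$ contractible components. By Lemma~\ref{l:shrink}(b), the claim is that the outer rectangle below is homotopy cartesian.
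\[
\xymatrix{
\Conf_k(X)\times_{X^k}\tA^d(N)^k\ar[r]\ar[d]&\tA^d(N)^k\ar[r]\ar[d]&A^d(N)^k\ar[d]\\
\Conf_k(X)\times_{X^k}\tA(X)^k\ar[r]&\tA(X)^k\ar[r]&A(X)^k
}
\]
The left square is obtained by restricting a map of fibrations over $X^k$ to $\Conf_k(X)$. The right square is a pullback of coverings. Both are therefore homotopy cartesian.
\end{proof}

\begin{corollary}\label{cor:framed}
Let $N$ and $N'$ be smooth structures on a manifold $X$ of dimension $n\geq4$. If $\sigma_N$ and $\sigma_{N'}$ are equivalent, then \eqref{eq:main} holds, compatibly with the maps to $\Map(L,X)$.
\end{corollary}

\begin{proof}
An equivalence $\sigma\to\sigma'$ over $A(X)$ induces a map $\Inj^\sigma(-,X)\to\Inj^{\sigma'}(-,X)$ over $\Map(-,X)$, which is an equivalence on finite unions of intervals. Apply $T_\infty$, Theorem~\ref{th:framed} and (T1).
\end{proof}

\section{Direction structures on Euclidean bundles}\label{s:bundles}

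Let $\iota\colon\RP^{n-1}\to A(\R^n)$ send $\pm v$ to the straight arc $t\mapsto tv$. Let $\Phi$ be a classifying space for fibrations each of whose fibers is equivalent to some homotopy fiber of $\iota$. Define
\[
\mathcal M_n=\Map(A(\R^n),\Phi),\qquad\mathcal B_n=\mathcal M_n\hq\TOP_n,
\]
where the mapping space is derived. The space $\mathcal B_n$ fibers over $B\TOP_n$ with fiber $\mathcal M_n$.

For an $\R^n$-bundle $\xi$, let $A(\xi)$ be the associated bundle with fiber $A(\R^n)$. By adjunction, the space of lifts to $\mathcal B_n$ of the classifying map of $\xi$ is $\Map(A(\xi),\Phi)$. So homotopy classes of lifts are the same as equivalence classes of spaces over $A(\xi)$ with the prescribed homotopy fibers.

In particular, let $G\subset\TOP_n$ be a subgroup and let $R\to A(\R^n)$ be a $G$-equivariant map with these homotopy fibers. Then $R\hq G\to A(\R^n)\hq G$ defines a lift $BG\to\mathcal B_n$ of $BG\to B\TOP_n$. Taking $G=\OO_n$ and the map $\iota$, we obtain
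\[
\lambda\colon B\OO_n\to\mathcal B_n .
\]
We write $\delta\colon\TOP_n/\OO_n\to\mathcal M_n$ for the induced map of homotopy fibers over $B\TOP_n$.

\begin{lemma}\label{l:tangent}
The map $\exp_*\colon A(\tau X)\to A(X)$ is an equivalence. Under it, for every smooth structure $N$ on $X$, the structure $\sigma_N$ corresponds to the lift $\lambda\circ\ell_N$.
\end{lemma}

\begin{proof}
The bundle $A(\tau X)$ is fiberwise equivalent to its subbundle of arcs with midpoint on the zero section. On this subbundle $\exp_*$ is a map over $X$, and it is an equivalence on fibers by Lemma~\ref{l:shrink}(a).

An isotopy of $\tau X$ inside the tangent microbundle changes $\exp_*$ by a homotopy. By the uniqueness in Kister's theorem we may therefore take $\tau X=TN$, with $\exp$ a fiberwise smooth embedding. The lift $\lambda\circ\ell_N$ is then represented by the map $\PP(TN)\to A(TN)$ given by straight arcs. Its composite with $\exp_*$ is $\sigma_N$ precomposed with an equivalence $\PP(TN)\to A^d(N)$.
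\end{proof}

By Corollary~\ref{cor:framed}, to prove \eqref{eq:main} for $n\geq4$ it now suffices to show that the lifts $\lambda\circ\ell_N$ and $\lambda\circ\ell_{N'}$ are homotopic.

\section{Proof of Theorems~\ref{th:a} and~\ref{th:c}}\label{s:proof_a}

\subsection{Arches}\label{ss:arches}
Write an arc in $\R^n=\R^{n-1}\times\R$ as $\gamma=(\omega,p)$. Call it an \emph{arch} if its height has the form
\[
p(t)=p(0)+at-bt^2,\qquad b\geq0,\quad(a,b)\neq(0,0).
\]
The only condition on the continuous path $\omega$ is that $\gamma$ be injective. Let $\widetilde R\subset\tA(\R^n)$ be the space of arches, and put $R=\widetilde R/C_2$. The subspace $R\subset A(\R^n)$ is invariant under $\TOP_{n-1}$.

For $(v,a)\in S^{n-1}\subset\R^{n-1}\times\R$ and $s\in[0,1]$, define
\[
j_s(v,a)(t)=(tv,\ at-s|v|^2t^2).
\]
This arc is injective: use the first coordinate if $v\neq0$ and the second if $v=0$. The homotopy $j_s$ is $\OO_{n-1}\times C_2$-equivariant. The map $j_0$ covers $\iota$, and $j_1$ takes values in $\widetilde R$.

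\begin{proposition}\label{p:arches}
The map $j_1\colon S^{n-1}\to\widetilde R$ is an equivalence.
\end{proposition}

The proof uses the path space model of the tangent sphere due to Nash and Fadell \cite{Nash,Fadell}. A height function with a single maximum also appears in Budney's null-homotopy of the inclusion of long knots in $\R^{n-1}$ into long knots in $\R^n$ \cite{Budney}.

\begin{proof}
Cover $\widetilde R$ by the open sets
\[
R_+=\{a>0\},\qquad R_-=\{a<0\},\qquad R_0=\{|a|<b\}.
\]
Their preimages under $j_1$ are the two open hemispheres and a band around the equator. It suffices to check that $j_1$ is an equivalence over these sets and over their intersections. Note that $R_+\cap R_-=\emptyset$.

The rescaling $\gamma(t)\mapsto\gamma(rt)$, $0<r\leq1$, preserves $R_+$ and replaces $(a,b)$ by $(ra,r^2b)$. It therefore moves any compact subset of $R_+$ into the subset $\{a>2b\}$. There $p$ is strictly increasing, so $\omega$ is arbitrary and the subset is convex. Hence $R_+$ is weakly contractible, and so is $R_-$.

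If $b>0$, the polynomial $p$ has its maximum at $c=a/2b$. Each of $R_0$, $R_0\cap R_+$, $R_0\cap R_-$ has the form $R_J=\{b>0,\ c\in J\}$ for an interval $J\subset(-\frac12,\frac12)$. Put $\rho=1-|c|$ and
\[
e(s)=\omega(c+\rho s)-\omega(c-\rho s),\qquad s\in[0,1].
\]
Two distinct parameters have the same height exactly when they are symmetric about $c$. So $(\omega,p)$ is injective if and only if $e$ lies in
\[
E=\{e\colon[0,1]\to\R^{n-1}\mid e^{-1}(0)=\{0\}\}.
\]
The assignment $\omega\mapsto e$ is linear. It has a right inverse depending continuously on $c$, given by $\omega(t)=0$ for $t\leq c$ and $\omega(t)=e(\min\{(t-c)/\rho,1\})$ for $t\geq c$. The straight-line homotopy in $\omega$ shows that $\gamma\mapsto(p,e)$ is a homotopy equivalence from $R_J$ to the product of $E$ with a convex set of polynomials.

Writing $e=|e|\cdot(e/|e|)$ identifies $E$ with the product of a convex set and $\Map((0,1],S^{n-2})$. Thus $\gamma\mapsto e(1)/|e(1)|$ is an equivalence $R_J\to S^{n-2}$. Its composite with $j_1$ is $(v,a)\mapsto v/|v|$, which is an equivalence on the band $j_1^{-1}(R_J)$.
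\end{proof}

Let $Z_n$ be the homotopy pushout of $B\OO_n\leftarrow B\OO_{n-1}\to B\TOP_{n-1}$. It maps to $B\TOP_n$.

\begin{corollary}\label{cor:extend}
The map $\lambda$ extends to a map $Z_n\to\mathcal B_n$ over $B\TOP_n$.
\end{corollary}

\begin{proof}
By Proposition~\ref{p:arches} and the homotopy $j_s$, the inclusion $R\subset A(\R^n)$ is $\OO_{n-1}$-equivariantly equivalent to $\iota$. Being $\TOP_{n-1}$-equivariant, it defines a lift $B\TOP_{n-1}\to\mathcal B_n$. This lift and $\lambda$ have homotopic restrictions to $B\OO_{n-1}$.
\end{proof}

\subsection{End of the proofs}

\begin{lemma}\label{l:conn}
The homotopy fiber $W_n$ of $Z_n\to B\TOP_n$ is $n$-connected for $n=5$ and $(n+1)$-connected for $n\geq6$.
\end{lemma}

\begin{proof}
Let $r$ be the asserted connectivity. By (S1), the map $\TOP_{n-1}/\OO_{n-1}\to\TOP_n/\OO_n$ is $r$-connected. Put
\[
Q_0=\TOP_n/\OO_{n-1},\qquad Q_1=\TOP_n/\OO_n,\qquad Q_2=\TOP_n/\TOP_{n-1}.
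\]
The homotopy fiber of a homotopy pushout is the homotopy pushout of the fibers, so $W_n$ is the homotopy pushout of $Q_1\leftarrow Q_0\to Q_2$.

On fibers over $Q_2$, the map $Q_0\to Q_1\times Q_2$ is the $r$-connected map above. Hence it is $r$-connected, and the induced map from $W_n$ to the join $Q_1*Q_2$ is $(r+1)$-connected. Passing to fibers over $Q_1$ instead, we see that $S^{n-1}\to Q_2$ is $r$-connected, so $Q_2$ is $(n-2)$-connected. The space $Q_1$ is $2$-connected by (S1) and (S2). The join is therefore $(n+2)$-connected, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:a}]
For $n\leq3$, homeomorphic manifolds are diffeomorphic. Let $n\geq5$, and regard $\ell_N$ and $\ell_{N'}$ as lifts of $\tau X$ to $Z_n$. The obstructions to a homotopy between them lie in the groups $H^i(X;\pi_iW_n)$, which vanish by Lemma~\ref{l:conn}. By Corollary~\ref{cor:extend}, the lifts $\lambda\circ\ell_N$ and $\lambda\circ\ell_{N'}$ are homotopic. Now apply Lemma~\ref{l:tangent} and Corollary~\ref{cor:framed}.
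\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:c}]
The isotopy identifies the mapping torus of $g$ with $N\times S^1$ as a topological bundle over $S^1$. This bundle thus has two fiberwise smooth structures. Their vertical tangent bundles give two lifts to $B\OO_n$ of the same map $N\times S^1\to B\TOP_n$. Since $W_n$ is $(n+1)$-connected, these lifts become homotopic in $Z_n$, and hence in $\mathcal B_n$. By the proof of Lemma~\ref{l:tangent}, applied to vertical tangent bundles, the two families of direction structures are equivalent as spaces over $A(N)\times S^1$.

Apply $T_\infty\Inj^\sigma(L,N)$ fiberwise over $S^1$. By Theorem~\ref{th:framed}, one family gives the fibration with fiber $\Emb(L,N)$ and monodromy $g_*$, and the other gives the trivial fibration. The two fibrations are equivalent, so $g_*$ is homotopic to the identity.
\end{proof}

\section{Alexander trick for arcs in contractible 4-manifolds}\label{s:alex}

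The first lemma is a locally flat counterpart of the Alexander trick for configuration categories of Boavida de Brito and Weiss \cite{BW2}.

\begin{lemma}\label{l:alex}
The space $T_\infty\tEmb_\partial(D^1,D^4)$ is weakly contractible.
\end{lemma}

\begin{proof}
Consider the square
\[
\xymatrix{
\Ebar_\partial(D^1,D^4)\ar[r]\ar[d]&\tEbar_\partial(D^1,D^4)\ar[d]\\
T_\infty\Ebar_\partial(D^1,D^4)\ar[r]&T_\infty\tEbar_\partial(D^1,D^4).
}
\]
By (D1) and (D2), the upper right corner is $\Omega^2\VV^t_{4,1}$. Restriction to the core maps all three spaces in (D4) compatibly to this corner. On the PL term this map is the double looping of the map in (D3). Hence the top arrow is an equivalence.

The left arrow is an equivalence by (T1), (T2) and (D2). If $U\in\mathcal O$ has $k$ interior components, then shrinking as in Lemma~\ref{l:shrink} identifies the space of immersions of $U$ with the $k$-th power of the space of arcs, in either category. By Lemma~\ref{l:shrink}(b), both $\Ebar_\partial(U,D^4)$ and $\tEbar_\partial(U,D^4)$ are then the homotopy fiber of $\Conf_k(\R^4)\to(\R^4)^k$. So the bottom arrow is an equivalence, and therefore the right arrow is one too.

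By (T1), (D2) and (D3), the space $\tImm_\partial(D^1,D^4)$ is connected and equivalent to its $T_\infty$. We have just shown that $\tEmb_\partial(D^1,D^4)\to T_\infty\tEmb_\partial(D^1,D^4)$ is an equivalence on homotopy fibers over this space. It is thus an equivalence, and its source is contractible by (D1).
\end{proof}

The passage from a disc to a contractible manifold by comparing configuration spaces follows \cite{KK,GRW}.

\begin{proposition}\label{p:alex}
Let $\Delta$ be a compact contractible topological 4-manifold with a collar, and let $a\neq b$ be points of $\partial\Delta$. Prescribe arcs to follow the collar lines at $a$ and $b$ near their ends. Then $T_\infty\tEmb_\partial(D^1,\Delta)$ is weakly contractible.
\end{proposition}

\begin{proof}
The boundary $\partial\Delta$ is connected, so $a$ and $b$ lie in the interior of a 3-disc in it. Thicken this disc along the collar to a 4-ball $D\subset\Delta$.

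For a finite set $F\subset\mathring D$, the map $\mathring D\setminus F\to\mathring\Delta\setminus F$ is a homology isomorphism by excision. Both spaces are simply connected, so it is an equivalence. Induction over the fibrations $\Conf_{k+1}\to\Conf_k$ shows that $\Conf_k(\mathring D)\to\Conf_k(\mathring\Delta)$ is an equivalence for all $k$. By Lemma~\ref{l:shrink}, $\tEmb_\partial(U,D)\to\tEmb_\partial(U,\Delta)$ is then an equivalence for all $U\in\mathcal O$. Take the homotopy limit and apply Lemma~\ref{l:alex}.
\end{proof}

\section{Proof of Theorem~\ref{th:b}}\label{s:proof_b}

Let $P$ be the Poincar\'e homology sphere. By Freedman \cite{Freedman2}, it bounds a compact contractible topological 4-manifold $\Delta$. Put $X=\Delta\cup(P\times[0,\infty))$. Together with an interior collar, the added part forms an open set $W=P\times(-1,\infty)\subset X$, with $\partial\Delta=P\times0$. We give $W$ the product smooth structure and consider
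\[
\phi\colon\PP(TW|_P)\simeq A^d(W)\to A(X).
\]

\subsection{Chords}

\begin{proposition}\label{p:chords}
Up to homotopy, $\phi$ factors as $\PP(TW|_P)\xrightarrow{\,r\,}Y\xrightarrow{\,\psi\,}A(X)$, where the restriction of $r$ to a fiber $\RP^3$ is an equivalence.
\end{proposition}

\begin{proof}
For $a\in P$, let $\gamma_-(a)$ and $\gamma_+(a)$ be the inward and outward vertical arcs $t\mapsto(a,1-t)$ and $t\mapsto(a,1+t)$ in $W$. Put $C=\Conf_2(P)$. Let $\Pi\to C$ be the fibration whose fiber over $(a,b)$ is the space of paths $[-2,2]\to\tA(X)$ from $\gamma_-(a)$ to $\gamma_+(b)$. The group $C_2$ acts on it by exchanging $a$ and $b$ and reversing both the paths and the arcs.

\smallskip
\noindent\emph{Step 1: a section of $\Pi$.}
For $U\in\mathcal O$ or $U=D^1$, let $\Ch(U)$ be the simplicial set of triples $(a,b,f)$. Here $(a,b)\in C$, and $f\colon U\to\Delta$ is a locally flat embedding which sends interior points to the interior, with $f(t)=(a,-1-t)$ near $t=-1$ and $f(t)=(b,t-1)$ near $t=1$. The same formulas extend $f$ to an embedding of $\hat U=U\cup[-3,-1]\cup[1,3]$ in $X$. We call the elements of $\Ch(D^1)$ \emph{chords}. A chord gives the path of arcs $s\mapsto f(s+\cdot)$, $s\in[-2,2]$. This defines an equivariant map over $C$,
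\[
\mathrm{sc}\colon\Ch(D^1)\to\Pi .
\]

Each $\Ch(U)\to C$ is a fibration, since isotopies of $P$ extend over the collar. As $\mathcal O$ is contractible, the homotopy fibers of $T_\infty\Ch(D^1)\to C$ are the spaces of Proposition~\ref{p:alex}. This map is therefore an equivalence.

We claim that $\mathrm{sc}$ factors through $T_\infty\Ch(D^1)$. Let $\mathrm{Aff}(\hat U)$ be the space of increasing affine maps $D^1\to\hat U$. Let $\Pi(U)$ be the space of triples $(a,b,g)$, where $(a,b)\in C$ and $g\colon\mathrm{Aff}(\hat U)\to\tA(X)$ sends $t\mapsto t-2$ to $\gamma_-(a)$ and $t\mapsto t+2$ to $\gamma_+(b)$. Composition with $f$ gives maps $\Ch(U)\to\Pi(U)$, natural in $U$ and compatible with the reflection. The midpoint map $\mathrm{Aff}(\hat U)\to\hat U$ is a homotopy equivalence. So the restriction $\Pi(D^1)\to\Pi$ is an equivalence, and $\Pi(D^1)\to T_\infty\Pi(D^1)$ is one by (T1), applied fiberwise over $C$. This proves the claim, equivariantly and over $C$.

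Since $T_\infty\Ch(D^1)\simeq C$ and $C_2$ acts freely on $C$, we obtain an equivariant section $\theta$ of $\Pi\to C$. Moreover, $\mathrm{sc}$ is equivariantly homotopic over $C$ to $(a,b,f)\mapsto\theta(a,b)$.

\smallskip
\noindent\emph{Step 2: the factorization.}
Let
\[
\widetilde Y=P_-\cup\bigl(C\times[-2,2]\bigr)\cup P_+
\]
be the double mapping cylinder of the two projections $C\to P$. Thus $(a,b,-2)$ is glued to $a\in P_-$ and $(a,b,2)$ to $b\in P_+$. The involution $(a,b,s)\mapsto(b,a,-s)$ is free, and we set $Y=\widetilde Y/C_2$. The maps $\gamma_-$, $\theta$, $\gamma_+$ assemble to an equivariant map $\widetilde Y\to\tA(X)$. Let $\psi$ be its quotient.

Choose a Riemannian metric on $P$ and a small $\varepsilon>0$. Let $C_0\cong S(TP)$ be the space of pairs at distance $\varepsilon$, and let $\widetilde Y_0\subset\widetilde Y$ be the double mapping cylinder formed from $C_0$. Fix a symmetric smooth convex U-shaped curve in the strip $[0,\varepsilon]\times(-1,\infty)$, running down one side and up the other. For $(a,b)\in C_0$, transplant it to the product of the geodesic from $a$ to $b$ with $(-1,\infty)$. This gives an equivariant family of smooth chords in $W$. Applying $\mathrm{sc}$ to it gives an equivariant map
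\[
\psi_0\colon\widetilde Y_0\to\tA^d(W)\simeq S(TP\oplus\R).
\]
By Step~1, its composite with $\tA^d(W)\to\tA(X)$ is equivariantly homotopic to the restriction of $\widetilde Y\to\tA(X)$.

The map $\psi_0$ sends $P_-$ and $P_+$ to the two polar sections of $S(TP\oplus\R)$. Along each cylinder line the base point moves from $a$ to $b$, while the tangent vector makes a half turn from one pole to the other through the direction of the geodesic. Letting $\varepsilon$ tend to $0$ deforms $\psi_0$ to the usual description of $S(TP\oplus\R)$ as the fiberwise suspension of $S(TP)$. So $\psi_0$ is an equivalence. We define $r$ to be the inverse of $\psi_0/C_2$ followed by the inclusion in $Y$. Then $\phi\simeq\psi\circ r$.

\smallskip
\noindent\emph{Step 3: the restriction to a fiber.}
Let $z\in P$ and let $B\subset P$ be the closed $\varepsilon$-ball around $z$. Under the deformation just described, the fiber of $S(TP\oplus\R)$ over $z$ corresponds to the 3-sphere
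\[
\Sigma_z=\{z\}\cup\bigl(\{z\}\times\partial B\times[-2,2]\bigr)\cup B\ \subset\ \widetilde Y_0,
\]
where $\{z\}\subset P_-$ and $B\subset P_+$. It remains to show that $\Sigma_z\subset\widetilde Y$ is an equivalence.

The map $\pi_1C\to\pi_1P\times\pi_1P$ is onto, so $\widetilde Y$ is simply connected by van Kampen's theorem. The projections $C\to P$ have the acyclic fiber $P\setminus\{z\}$, so they are homology isomorphisms. Hence so is the inclusion $P_+\subset\widetilde Y$. Finally, the 4-chain $\{z\}\times(P\setminus\mathring B)\times[-2,2]$ is a homology between $\Sigma_z$ and $\pm P_+$, because its face at $s=-2$ collapses to a point. Thus $\Sigma_z\subset\widetilde Y$ is a homology isomorphism of simply connected spaces.
\end{proof}

\subsection{End of the proof}
Let $\kappa$ be the generator of $\pi_3(\TOP_4/\OO_4)=\Z/2$.

\begin{corollary}\label{cor:ks}
The element $\delta_*(\kappa)\in\pi_3(\mathcal M_4)$ is zero.
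\end{corollary}

\begin{proof}
Trivialize $\tau X$ over the contractible manifold $X$. The smooth structure of $W$ then gives a map $\ell\colon P\to\TOP_4/\OO_4$. It is not null-homotopic. Otherwise the tangent microbundle of the union of $\Delta$ with the $E_8$ plumbing would lift to $B\OO_4$, whereas this manifold has non-zero Kirby--Siebenmann invariant \cite{Freedman2}. By (S1) and (S2) it follows that $\ell\simeq\kappa\circ q$, where $q\colon P\to S^3$ collapses the complement $P_0$ of an open disc. The suspension of $P_0$ is contractible. By the Puppe sequence it is therefore enough to show that $\delta\circ\ell$ is null-homotopic.

The adjoint of $\delta\circ\ell$ classifies the map $\PP(TW|_P)\to P\times A(\R^4)$ given by straight arcs. For $x\in X$, the maps $\exp_*\colon A(\R^4)=A(\tau_xX)\to A(X)$ are equivalences, by Lemma~\ref{l:shrink}(a) and the contractibility of $X$. They form a family parametrized by $X$, which is homotopic to a constant one. So we may identify the map classified by $\delta\circ\ell$ with
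\[
(\pi,\phi)\colon\PP(TW|_P)\to P\times A(X),
\]
where $\pi$ is the bundle projection. By Proposition~\ref{p:chords}, this is homotopic to the equivalence $(\pi,r)\colon\PP(TW|_P)\to P\times Y$ followed by $\mathrm{id}_P\times\psi$. It is thus pulled back along the projection to $A(X)$, which says that $\delta\circ\ell$ is homotopic to a constant map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:b}]
We show that $\lambda\circ\ell_N$ and $\lambda\circ\ell_{N'}$ are homotopic. For this we may assume that $N$ is connected.

First, $\cs(h)$ is the reduction of an integral class. Its Bockstein is a 2-torsion element of $H^4(N;\Z)$. This group is torsion-free unless $N$ is closed and non-orientable. In that case reduction modulo $2$ is injective on it, and the Bockstein reduces to $Sq^1\cs(h)=w_1(N)\smile\cs(h)=0$ by Wu's formula.

Since $S^3\to K(\Z,3)$ is 4-connected, $\cs(h)$ is pulled back from the generator along a smooth map $N\to S^3$. The preimage of a regular value is a properly embedded 1-manifold $K$, dual to $\cs(h)$, with a closed tubular neighborhood $K\times D^3$. The bundle $TN$ is trivial on this neighborhood. Choose a trivialization. It identifies lifts over $K\times D^3$ to $B\OO_4$ and to $\mathcal B_4$ with maps to $\TOP_4/\OO_4$ and to $\mathcal M_4$. The lift $\ell_N$ becomes the constant map, and composition with $\lambda$ becomes composition with $\delta$.

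Let $\ell''$ be the lift that equals $\ell_N$ outside $K\times D^3$ and is given inside by
\[
K\times D^3\to D^3/\partial D^3\xrightarrow{\ \kappa\ }\TOP_4/\OO_4 .
\]
Its difference class with $\ell_N$ is dual to $K$, so it equals $\cs(h)$. Hence $\ell''$ is homotopic to $\ell_{N'}$. On the other hand, a based null-homotopy of $\delta\circ\kappa$, which exists by Corollary~\ref{cor:ks}, gives a homotopy from $\lambda\circ\ell''$ to $\lambda\circ\ell_N$ supported in $K\times D^3$. Thus $\lambda\circ\ell_{N'}$ and $\lambda\circ\ell_N$ are homotopic. Lemma~\ref{l:tangent} and Corollary~\ref{cor:framed} complete the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} S. Akbulut, J. McCarthy. Casson's invariant for oriented homology 3-spheres. \emph{Math. Notes} 36, Princeton University Press, 1990.

\bibitem{AS} G. Arone, M. Szymik. Spaces of knotted circles and exotic smooth structures. \emph{Canad. J. Math.} 74 (2022), 1--23.

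\bibitem{BW1} P. Boavida de Brito, M. Weiss. Manifold calculus and homotopy sheaves. \emph{Homology Homotopy Appl.} 15 (2013), no.~2, 361--383.

\bibitem{BW2} P. Boavida de Brito, M. Weiss. Spaces of smooth embeddings and configuration categories. \emph{J. Topol.} 11 (2018), 65--143.

\bibitem{Budney} R. Budney. A family of embedding spaces. \emph{Geom. Topol. Monogr.} 13 (2008), 41--83.

\bibitem{BG} R. Budney, D. Gabai. Knotted 3-balls in $S^4$. arXiv:1912.09029.

\bibitem{CS} S. Cappell, J. Shaneson. Some new four-manifolds. \emph{Ann. of Math. (2)} 104 (1976), 61--72.

\bibitem{CK} J. C. Cha, B. Kim. Smoothing topological isotopy of surfaces in 4-manifolds with a boundary geometric dual. arXiv:2609.28598.

\bibitem{Fadell} E. Fadell. Generalized normal bundles for locally-flat imbeddings. \emph{Trans. Amer. Math. Soc.} 114 (1965), 488--513.

\bibitem{Freedman1} M. Freedman. A fake $S^3\times\R$. \emph{Ann. of Math. (2)} 110 (1979), 177--201.

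\bibitem{Freedman2} M. Freedman. The topology of four-dimensional manifolds. \emph{J. Differential Geom.} 17 (1982), 357--453.

\bibitem{FQ} M. Freedman, F. Quinn. Topology of 4-manifolds. \emph{Princeton Math. Ser.} 39, Princeton University Press, 1990.

\bibitem{GRW} S. Galatius, O. Randal-Williams. The Alexander trick for homology spheres. \emph{Int. Math. Res. Not. IMRN}, 2024.

\bibitem{GK} T. Goodwillie, J. Klein. Multiple disjunction for spaces of smooth embeddings. \emph{J. Topol.} 8 (2015), 651--674.

\bibitem{GW} T. Goodwillie, M. Weiss. Embeddings from the point of view of immersion theory.~II. \emph{Geom. Topol.} 3 (1999), 103--118.

\bibitem{KS} R. Kirby, L. Siebenmann. Foundational essays on topological manifolds, smoothings, and triangulations. \emph{Ann. of Math. Stud.} 88, Princeton University Press, 1977.

\bibitem{Kister} J. Kister. Microbundles are fibre bundles. \emph{Ann. of Math. (2)} 80 (1964), 190--199.

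\bibitem{KK} B. Knudsen, A. Kupers. Embedding calculus and smooth structures. \emph{Geom. Topol.} 28 (2024), 353--392.

\bibitem{Kreck} M. Kreck. Some closed 4-manifolds with exotic differentiable structure. In: Algebraic topology, Aarhus 1982, \emph{Lecture Notes in Math.} 1051, Springer, 1984, 246--262.

\bibitem{Lashof} R. Lashof. Embedding spaces. \emph{Illinois J. Math.} 20 (1976), 144--154.

\bibitem{Milnor} J. Milnor. Microbundles.~I. \emph{Topology} 3 (1964), suppl.~1, 53--80.

\bibitem{Nash} J. Nash. A path space and the Stiefel--Whitney classes. \emph{Proc. Nat. Acad. Sci. USA} 41 (1955), 320--321.

\bibitem{ST} P. Salvatore, V. Turchin. On the smoothing theory delooping of disc diffeomorphism and embedding spaces. arXiv preprint, 2024.

\bibitem{Sinha} D. Sinha. The topology of spaces of knots: cosimplicial models. \emph{Amer. J. Math.} 131 (2009), 945--980.

\bibitem{Thom} R. Thom. Espaces fibr\'es en sph\`eres et carr\'es de Steenrod. \emph{Ann. Sci. \'Ecole Norm. Sup. (3)} 69 (1952), 109--182.

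\bibitem{Viro} O. Viro. Space of smooth 1-knots in a 4-manifold: is its algebraic topology sensitive to smooth structures? \emph{Arnold Math. J.} 1 (2015), 83--89.

\bibitem{Weiss} M. Weiss. Embeddings from the point of view of immersion theory.~I. \emph{Geom. Topol.} 3 (1999), 67--101.

\end{thebibliography}
\end{document}
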